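\documentclass[12pt]{article}
\usepackage{times}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Af}{{\mathbb A}_{\rm f}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Qcm}{\QQ^{\rm cm}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bs}{\backslash}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Mat}{{\rm M}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Lie}{{\rm Lie}\,}
\newcommand{\disc}{{\rm disc}\,}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ab}{{\rm ab}}

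\begin{document}

\title{The conjectures of Andr\'e and Oort for covers of Shimura varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

Our starting point is the following statement, conjectured by Andr\'e and Oort.

\begin{thm}[Pila, Shankar, Tsimerman \cite{PST}]\label{AO}
An irreducible closed subvariety of a Shimura variety in which the special points
are Zariski dense is of Hodge type.
\end{thm}

The case of curves is Andr\'e's conjecture. Yafaev \cite{Ya} proved it under the
Generalised Riemann Hypothesis (GRH), building on \cite{EY}. Klingler, Ullmo and
Yafaev \cite{KY,UY} treated all dimensions under the GRH. The hypothesis was removed
by Pila \cite{Pi} for products of modular curves, by Tsimerman \cite{Ts} for
${\mathcal A}_g$, and in \cite{PST} in general.

In this article we replace the subvariety by an arbitrary variety with a generically
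finite map to a Shimura variety. Theorem~\ref{AO} describes the image of such a map.
We determine the variety itself.

Let $Y$ be a geometrically irreducible variety over a number field $F$, and let
$f\colon Y_{\Qb}\to\Sh_K(G,X)_{\Qb}$ be generically finite onto its image. We call $f$
\emph{locally symmetric} if it is birationally equivalent, over $\Sh_K(G,X)_\CC$, to a map
$$
\Gamma'\bs X_M^+\longrightarrow \Sh_K(G,X)_\CC,\qquad x\longmapsto [x,g].
$$
Here $(M,X_M)$ is a Shimura subdatum, $g\in G(\Af)$, and $\Gamma'$ is an arithmetic
group of automorphisms of $X_M^+$. We say that $f$ is \emph{of Hodge type} if moreover
$\Gamma'$ contains the image of a congruence subgroup of the simply connected cover of
$M^{\rm ad}$. In that case $Y$ is birational to a connected Shimura variety.

Every cover of a Shimura variety has many points lying over special points, so the
hypothesis must involve their fields of definition. Let $\Qcm$ be the compositum of all
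CM fields. We call a subset of $Y(\Qb)$ \emph{abelian} if there is an integer $d$ such
that each of its points is rational over an abelian extension of $E\Qcm$, for some
extension $E/F$ of degree at most $d$, which may depend on the point.

We say that an adjoint group satisfies $(*)$ if none of its simple factors is a unitary
group of type $A_r$, $r\geq2$, over a noncommutative division algebra.

\begin{thm}\label{main}
Suppose that $Y$ contains a Zariski dense abelian set of points whose images under $f$
are special. Then $f$ is locally symmetric. If the group $M^{\rm ad}$ satisfies $(*)$,
in particular if $Y$ is a curve, then $f$ is of Hodge type.
\end{thm}

By the theory of canonical models, the special points of a Shimura variety form an
abelian set. So for a closed immersion Theorem~\ref{main} is Theorem~\ref{AO}, which we
use and do not reprove. For the same reason, every $f$ of Hodge type satisfies the
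hypothesis. Double covers show that the bound $d$ cannot be dropped, and that
abelian extensions cannot be replaced by metabelian ones.

The proof uses the zero-free half-plane for Hecke $L$-functions obtained in the recent
preprint of Liu \cite{Li}, which extends \cite{O1}. This plays the part that the GRH
plays in \cite{Ya}, and the GRH would of course also suffice. The last assertion of
Theorem~\ref{main}, and only that one, also uses the preprints \cite{O2} and \cite{Ra}.
We have not removed the condition $(*)$. It is there because the computation of the
metaplectic kernel in \cite{PR1} is conditional for the excluded groups.

The closest earlier result is the cyclotomic Hilbert irreducibility theorem of
Dvornicich and Zannier \cite{DZ}, which is the analogous statement for torsion points
of tori. Zannier \cite{Za} conjectured the analogue for abelian varieties and observed
that it contains the Manin-Mumford conjecture. As in those settings, the result can be
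read as an irreducibility theorem. For a component $S$ of $\Sh_K(G,X)$, let $\cM^+$ be
the field of modular functions over $\Qb$ for all congruence subgroups of the simply
connected cover of $G^{\rm ad}$.

\begin{thm}\label{main2}
Suppose that $G^{\rm ad}$ satisfies $(*)$ and that $S$ is defined over $F$. Let
$P\in F(S)[y]$ be monic and irreducible over $\cM^+$. Then $P(s,y)$ is irreducible over
$(F\Qcm)^{\ab}$ for all special points $s$ outside a finite union of proper subvarieties
of Hodge type.
\end{thm}

The strategy is as follows. A special point $s$ of large degree lies on a smallest
subvariety $V$ of small degree. We show that $V$ is of Hodge type, using the criterion
by Hecke correspondences of \cite{EY} and \cite{KY}. If $s$ has an abelian preimage in a
cover, then the conjugates of this preimage satisfy many Frobenius congruences at a small
split prime. An auxiliary polynomial shows that this forces a component of the cover
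above $V$ to be stable under Hecke correspondences. Such a component has nearly abelian
points over other special points of $V$, of much smaller degree than $s$. Starting again
from one of these we get a larger subvariety, and after finitely many steps we reach the
whole Shimura variety.

Combining Frobenius congruences with the product formula goes back to Dobrowolski
\cite{Do} and to Amoroso and Dvornicich \cite{AD}. Making a noncongruence cover
exponentially large by means of its Hecke translates is an idea of Calegari, Dimitrov and
Tang \cite{CDT}. Lemma~\ref{basis} is a comparison between volume and discriminant of the
kind found in \cite{EMV}; we give a direct proof of the form that we need.

\section{Special points and special subvarieties.}

In this section we compare special points with the subvarieties of Hodge type, or
\emph{special subvarieties}, that contain them.

Until Section~\ref{end} the group $G$ is adjoint and embedded in $\GL_{n,\QQ}$. The group
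$K=\prod K_\ell\subset\GL_n(\hat\ZZ)$ is neat, and $S=\Gamma\bs X^+$ is the image of
$X^+\times\{1\}$. We take for $F$ a Galois number field that contains the reflex field
and over which $S$ is defined. We write $\Sh$ for the limit of the Shimura varieties over
all levels. It carries commuting actions of $G(\Af)$ and $\Gal(\Qb/F)$, and it is
pro-\'etale over $\Sh_K(G,X)$.

Degrees are taken with respect to a very ample power $\cL$ of the Baily-Borel line
bundle, or its pull-back to a higher level. These bundles are preserved by $G(\Af)$. For
an irreducible subvariety $V$ over $\Qb$, let $\kappa(V)$ be $20$ plus the sum of the
degrees of the conjugates of $V$ over $F$. By B\'ezout's theorem, $\kappa$ grows at most
polynomially when one takes a component of an intersection or of a singular locus. For a
component of the image under a Hecke correspondence, the bound is also polynomial in the
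degree of the correspondence.

A special subvariety $V\subset S$ is the image of a subdomain $X_V^+\subset X^+$. Let
$M_V$ be its generic Mumford-Tate group and $H_V$ the derived group of $M_V$, with Lie
algebras $\fm_V$ and $\fh_V$. No $\QQ$-simple factor of $H_V$ is compact over $\RR$. The
Zariski closure $\tilde V$ of $[X_V^+,1]$ in $\Sh$ is a connected component of the
Shimura variety of $M_V$ at infinite level.

For a special point $s$ we choose $x\in X^+$ above it and put $\tilde s=[x,1]$. We write
$T$ for the Mumford-Tate group of $x$ and $\mu$ for its Hodge cocharacter. We write $E$
for the compositum of $F$ and the splitting field of $T$; it is Galois of bounded degree
over $\QQ$. The objects attached to a point $s'$ are $x'$, $T'$, $\mu'$, $E'$.

We shall work with sequences, whose index we omit. We fix a non-principal ultrafilter on
the set of indices, and assertions about sequences are meant to hold for a set of indices
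in this ultrafilter. \emph{Bounded} means bounded independently of the index. If $s$ is a
sequence of special points with $\kappa(s)\to\infty$, a sequence of numbers is
\emph{$s$-small} if it is at most
$$
\exp\bigl((\log\log\kapp(s))^{O(1)}\bigr).
$$

\begin{thm}\label{env}
\begin{enumerate}
\item Let $s$ be a sequence of special points with $\kappa(s)\to\infty$. There is a
sequence of special subvarieties $V\ni s$ of positive dimension, smooth at $s$, with
$\kappa(V)$ $s$-small, and contained in every irreducible $Z\ni s$ with $\kappa(Z)$
$s$-small. We call $V$ the \emph{envelope} of $s$, and we choose $X_V^+$ through $x$.
\item Let $V$ be a sequence of special subvarieties of positive dimension, and let
$\kappa\geq\kappa(V)$ with $\kappa\to\infty$. There is a special point $x'\in X_V^+$ with
$\kappa<\kappa(s')\leq\kappa^{O(1)}$ whose envelope $V'$ satisfies
$X_{V'}^+\supset X_V^+$. Moreover $T'$ contains a maximal torus of $H_V$, and $w\mu'$ is
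a Galois conjugate of $\mu'$ for every $w$ in the Weyl group of that torus.
\end{enumerate}
\end{thm}

\subsection{Reciprocity, split primes and heights.}

For a cocharacter $\nu$ of $T$ put
$r_\nu=N_{E/\QQ}\circ\nu\colon(\Af\otimes E)^*\to T(\Af)$. An element of $\Gal(\Qb/E)$
corresponding to the idele $a$ sends $[x,g]$ to $[x,r_\mu(a)g]$. If $\nu$ is an integral
combination of Galois conjugates of $\mu$, then every value of $r_\nu$ is a value of
$r_\mu$. In that case $\tilde s\,r_\nu(a)$ is conjugate to $\tilde s$ over $E$.

If $\ell$ splits completely in $E$, a place $v\mid\ell$ turns $\nu$ into a cocharacter
$\nu_v$ over $\QQ_\ell$. The element $\nu_v(\ell)$ is the image under $r_\nu$ of a
uniformiser at $v$. Let $R_s$ be the intersection of $\Mat_n(\ZZ)$ with the $\QQ$-algebra
generated by $T(\QQ)$. If $\ell$ splits in $E$ and does not divide $\disc R_s$, then $T$
is diagonal in a basis of $\ZZ_\ell^n$.

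\begin{thm}[Liu \cite{Li}]\label{liu}
There is an absolute constant $\beta<1$ such that no $L$-function of a finite order Hecke
character of a number field has a zero of real part greater than $\beta$.
\end{thm}

The explicit formula then gives the following effective Chebotarev theorem.

\medskip\noindent
(C) \emph{Let $E_0$ be a number field of bounded degree. Let $E_1/E_0$ be abelian of
degree $q$ and conductor $\mathfrak f$. If
$B\geq(2q\log(3|\disc E_0|N\mathfrak f))^{c}$, with $c$ a large enough constant, then each
element of $\Gal(E_1/E_0)$ is the Frobenius of $\gg B/(q\log B)$ primes of degree one and
norm at most $B$.}

\begin{prop}\label{height}
Let $h$ be a logarithmic Weil height on $S$. For special points $s$ we have
$$
|\disc R_s|\leq\kappa(s)^{O(1)},\qquad |\disc E|\leq\kappa(s)^{O(1)},\qquad
h(s)\ll\log\kappa(s).
$$
\end{prop}

\begin{proof}
Let $\Delta$ be $|\disc E|$ times the index of $K\cap T(\Af)$ in the maximal compact
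subgroup of $T(\Af)$. The lower bound for Galois orbits of \cite{BSY} and \cite{PST} says
that $\Delta\leq\kappa(s)^{O(1)}$. By \cite[\S4]{DO} we have
$|\disc R_s|\ll\Delta^{O(1)}$.

The height bound stated in \cite{PST} is $\Delta^{o(1)}$, and we need the following
feature of its proof (see \S1.2, \S1.4 and \S10 there). All the comparisons of heights in
it have logarithmic error terms. They bound $h(s)$ by $O(\log 2\Delta)$ plus a bounded
multiple of the absolute values of the Faltings heights of boundedly many abelian
varieties. These have complex multiplication by maximal orders of CM fields of bounded
degree and discriminant $(2\Delta)^{O(1)}$.

By the averaged Colmez formula \cite{AGHM,YZ} and Bost's lower bound, as in \cite{Ts},
each of these Faltings heights is $O(\log2\Delta+|L'(1,\chi)/L(1,\chi)|)$. Here $\chi$ is
the quadratic character attached to the CM field. Theorem~\ref{liu}, used in place of the
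Brauer-Siegel theorem, gives $L'(1,\chi)/L(1,\chi)\ll\log2\Delta$.
\end{proof}

In particular there are only finitely many special points with bounded $\kappa$.

\subsection{Construction of the envelope.}

Let $H\subset G$ be semisimple, and let $H_\lambda$ be a $\QQ_\ell$-simple factor of
$H_{\QQ_\ell}$. We write $H_\lambda^+$ for the image of the $\QQ_\ell$-points of its
simply connected cover. If $H_\lambda$ is isotropic, then $H_\lambda^+$ is compactly
generated and has no proper open subgroup of finite index.

\begin{lem}\label{tits}
Let $U\subset G(\QQ_\ell)$ be a subgroup that normalises $H_\lambda$, contains an open
subgroup of $H_\lambda(\QQ_\ell)$, and acts unboundedly on $\Lie H_\lambda$. Then
$H_\lambda$ is isotropic and $U\supset H_\lambda^+$.
\end{lem}

\begin{proof}
If the open subgroup $U\cap H_\lambda(\QQ_\ell)$ were compact, $U$ would preserve the
lattice spanned by the logarithms of its elements. A non-compact open subgroup contains
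$H_\lambda^+$, by a theorem of Tits \cite{Pr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{env}(1)]
Among the sequences of irreducible subvarieties through $s$ with $s$-small $\kappa$,
choose one, $V$, of least dimension. The dimension is positive, because $\kappa(s)$ is
not $s$-small. By minimality $V$ is contained in every $Z$ as in the statement, and $s$
is not in its singular locus. It remains to show that $V$ is special.

Let $\cV$ be the analytic component through $x$ of the preimage of $V$ in $X^+$. Let $M$
be its generic Mumford-Tate group and put $H=M^{\rm der}$. Let $\tilde V$ be the unique
irreducible component through $\tilde s$ of the preimage of $V$ in $\Sh$.

By (C) there is an $s$-small prime $\ell$ that splits in $E$, does not divide
$\disc R_s$, and satisfies $K_\ell=G(\QQ_\ell)\cap\GL_n(\ZZ_\ell)$. Put $t=\mu_v(\ell)$
for some $v\mid\ell$, and take $\sigma\in\Gal(\Qb/E)$ with $\sigma\tilde s=\tilde st$.
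The image of $\sigma\tilde Vt^{-1}$ in $S$ passes through $s$ and has $s$-small $\kappa$,
so it equals $V$. Hence $\sigma\tilde V=\tilde Vt$.

Let $K'\subset K$ be the kernel of reduction modulo $\ell$. Some power $\sigma^j$, with
$j\geq1$, fixes the image of $\tilde V$ at level $K'$. So $[\cV,t^j]$ and $[\cV,1]$ have
the same image at that level. As $G(\QQ)$ is countable, there is $\gamma\in G(\QQ)$ with
$\gamma\cV=\cV$ and $\gamma\in t^jK'$.

The weights of $\mu$ on $\Lie G$ are $0,\pm1$. Therefore $\ell^j\Ad\gamma$ preserves the
lattice $\Lie G_{\QQ_\ell}\cap\Mat_n(\ZZ_\ell)$, and modulo $\ell$ it is the projector
onto the space of weight $-1$. Let $H'$ be a $\QQ$-simple factor of $H$. The projector is
nonzero on $\Lie H'$, and a power of $\gamma$ normalises every simple factor of
$H_{\QQ_\ell}$. This power thus has an eigenvalue of absolute value greater than $1$ on
$\Lie H_\lambda$, for some factor $H_\lambda$ of $H'_{\QQ_\ell}$.

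Let $U$ be the closure in $G(\QQ_\ell)$ of the group of elements of $G(\QQ)$ that
preserve $\cV$ and lie in $K_p$ for all $p\neq\ell$. For $g\in U$, the image of $[\cV,g]$
in $S$ is $V$. As $V$ contains a special point, its connected algebraic monodromy group
is $H$, by \cite{An}. Hence $U$ contains an open subgroup of $H(\QQ_\ell)$, and
Lemma~\ref{tits} gives $U\supset H_\lambda^+$.

It follows that $\delta^{-1}\cV$ maps onto $V$ for every
$\delta\in H'(\QQ)^+\cap H_\lambda^+K$. By strong approximation these $\delta$ are dense
in $H'(\RR)^+$. So $\cV$ is stable under $H'(\RR)^+$ for every $H'$, and $V$ is special.
\end{proof}

\subsection{Special points of polynomial degree.}

Each $z\in X^+$ defines a Hodge norm $\|\cdot\|_z$ on $\Mat_n(\RR)$ and on its exterior
powers. We have $\|gw\|_{gz}=\|w\|_z$ and $|\tr(ab)|\leq\|a\|_z\|b\|_z$. The groups
$H_{V,\RR}$ lie in finitely many conjugacy classes, so the constants below do not depend
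on $V$.

\begin{lem}\label{basis}
Let $V$ be special. There are a point $z_0\in X_V^+$ and a basis of $\fh_V$ consisting of
matrices $\xi_i\in\Mat_n(\ZZ)$ with $\|\xi_i\|_{z_0}\leq\kappa(V)^{O(1)}$.
\end{lem}

\begin{proof}
Write $H=H_V$ and $\kappa=\kappa(V)$, and let $\Gamma_V$ be the stabiliser of $X_V^+$ in
$\Gamma$. The quotient by $H$ of the normaliser of $M_V$ is compact over $\RR$, so
neatness gives $\Gamma_V\subset H(\QQ)$. The map $\Gamma_V\bs X_V^+\to V$ is birational,
and therefore its source has volume $O(\kappa)$. By the Kazhdan-Margulis theorem we may
choose $z_0$ so that the unit ball around its image has volume $\gg1$.

Let $\Gamma_R$ be generated by the elements of $\Gamma_V$ that move $z_0$ by at most
$2R$. The ball of radius $R$ around $z_0$ in $\Gamma_R\bs X_V^+$ injects into
$\Gamma_V\bs X_V^+$. We claim that $\Gamma_R$ is Zariski dense in $H$ for some
$R\ll\log\kappa$.

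Suppose that its Zariski closure $N$, which is connected by neatness, is not $H$. If $N$
is not normal, let $w$ span the top exterior power of $\Lie N$. If $N$ is normal, let $w$
be a nonzero rational vector in the complementary ideal. In both cases $\Gamma_R$ fixes
$w$ up to sign, while the product $H^{\rm nc}$ of the non-compact factors of $H_\RR$ does
not fix $w$. Replace $w$ by its projection onto the sum of the nontrivial isotypic
components for $H^{\rm nc}$.

The function $\phi(z)=\log\|w\|_z$ on $\Gamma_R\bs X_V^+$ has bounded gradient. A tangent
vector $\xi$ at $z$ acts as a symmetric operator, and the second derivative of $\phi$
along the corresponding geodesic is
$$
2\bigl(\|\xi w\|_z^2\|w\|_z^2-\langle\xi w,w\rangle_z^2\bigr)/\|w\|_z^4 .
$$
This is nonnegative. It cannot vanish for all $\xi$, since these generate
$\Lie H^{\rm nc}$. By homogeneity, and compactness of the set of unit vectors in the
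nontrivial components, the Laplacian of $\phi$ is $\gg1$. The divergence theorem shows
that the volume $v(r)$ of the ball of radius $r$ satisfies $v'(r)\gg v(r)$. Hence
$e^{cR}\ll v(R)\ll\kappa$ for some $c>0$, and the claim follows.

Thus $H$ is the Zariski closure of a group generated by integral matrices of norm
$\kappa^{O(1)}$. The semisimple algebra $A\subset\Mat_n(\QQ)$ spanned by $H(\QQ)$ has a
basis consisting of words of length at most $n^2$ in these generators. The trace form on
$A$ is nondegenerate, and its Gram matrix has integer entries of size $\kappa^{O(1)}$. So
the generators act on $A$, by left multiplication, through matrices of multiplicative
height $\kappa^{O(1)}$.

The group $H\subset\GL(A)$ is the fixer of its invariant tensors of bounded degree. These
tensors, and then $\fh_V\subset A$, are obtained by solving linear systems of bounded
size and of height $\kappa^{O(1)}$. Clearing denominators gives the basis.
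\end{proof}

Call $a\in\fh_V\cap\Mat_n(\ZZ)$ \emph{elliptic} if the following conditions hold. Its
centraliser $T_a$ in $H_V$ is a maximal torus, compact over $\RR$. The fixed point
$x_a\in X_V^+$ of $T_a(\RR)$ is within distance $1$ of $z_0$. Distinct weights of $T_a$
on $\Qb^n$ take distinct values on $a$.

The first two conditions hold on a cone of fixed aperture for $\|\cdot\|_{z_0}$. The last
one holds outside a hypersurface of bounded degree. The Gram matrix $(\tr(\xi_i\xi_j))$
is integral and nondegenerate. Hence, once $B$ exceeds a fixed power of $\kappa(V)$, a
proportion at least $\kappa(V)^{-O(1)}$ of the elements $\sum n_i\xi_i$ with integers
$|n_i|\leq B$ are elliptic.

\begin{lem}\label{fixed}
If $a$ is elliptic, then $x_a$ is special, and its image $s_a$ satisfies
$\kappa(s_a)\leq(\kappa(V)+\|a\|_{z_0})^{O(1)}$.
\end{lem}

\begin{proof}
The Mumford-Tate group of $x_a$ centralises $T_a$ in $M_V$, so it is a torus.

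The eigenvalues of $a$ generate a Galois field $E_a$ that splits $T_a$. Choose a regular
cocharacter $\nu$ of $T_a$ with bounded weights. No root is trivial on the image of
$N_{E_a/\QQ}\circ\nu$. So $\gamma=N_{E_a/\QQ}(\nu(\alpha))$ has no root value equal to
$1$, for some nonzero polynomial $\alpha$ in the eigenvalues with bounded degree and
bounded integer coefficients. By Lagrange interpolation, $\gamma$ and $\gamma^{-1}$ are
polynomials in $a$ whose coefficients have height polynomial in $\|a\|_{z_0}$. The index
of $K\cap\gamma K\gamma^{-1}$ in $K$ is therefore also polynomial in $\|a\|_{z_0}$.

Let $\pi_1,\pi_2$ be the two projections of the Hecke correspondence given by $\gamma$.
Consider the normalisation of the preimage under $\pi_1$ of the union of the conjugates
of $V$. On it the equation $\pi_1=\pi_2$ is given by sections of $\cL^2$, and it is
defined over $F$. The point $x_a$ gives an isolated solution, because it is an isolated
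fixed point of $\gamma$ on $X_V^+$. B\'ezout's theorem bounds the number of its
conjugates.
\end{proof}

\begin{prop}\label{finite}
The algebra $\fm_V$ also has a basis of integral matrices of norm $\kappa(V)^{O(1)}$ at
$z_0$. The connected centre of $M_V$ splits over a Galois field of bounded degree and
discriminant $\kappa(V)^{O(1)}$. There are only finitely many special subvarieties with
bounded $\kappa$.
\end{prop}

\begin{proof}
By Lemma~\ref{fixed} there is a special point $x\in X_V^+$, within distance $1$ of $z_0$,
with $\kappa(s)\leq\kappa(V)^{O(1)}$. We have $\fm_V=\fh_V+\Lie T$, so $E$ splits the
connected centre. The space $\Lie T$ is spanned by the elements
$(\disc R_s)\,{\rm Tr}_{E/\QQ}(\alpha\,d\mu)$, where $\alpha$ runs through a reduced basis
of the integers of $E$. These are integral matrices, of norm $\kappa(V)^{O(1)}$ by
Proposition~\ref{height}. Finally, $V$ is determined by $x$ and $\fm_V$. If $\kappa(V)$
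is bounded, there are finitely many such pairs modulo $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{env}(2)]
Fix a constant $c_1$, to be used below for B\'ezout's theorem. Consider the special
subdomains $X_W^+\subsetneq X_V^+$ that pass within distance $1$ of $z_0$ and have
$\kappa(W)\leq\kappa^{c_1}$. The exterior product $\omega$ of the basis of $\fm_W$ given
by Proposition~\ref{finite} has the same norm at all points of $X_W^+$. Hence
$\|\omega\|_{z_0}\leq\kappa^{O(1)}$. It is determined by its trace pairings with the
exterior products of the basis of $\fm_V$, and these are integers of size
$\kappa^{O(1)}$. So there are at most $\kappa^{O(1)}$ such algebras $\fm_W$, and none of
them contains $\fh_V$.

Let $f_0\in\ZZ[y]$ be a monic polynomial of height $\kappa^{O(1)}$ defining the field of
Proposition~\ref{finite}. Consider the product of $f_0$ and the characteristic polynomial
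of $\sum n_i\xi_i$, with the $n_i$ as variables. Its geometric Galois group is the Weyl
group of $H_V$, acting trivially on the roots of $f_0$. By Cohen's quantitative form of
Hilbert's theorem \cite[Theorem 2.1]{Co}, the Galois group is preserved at all integer
points with $|n_i|\leq B$, except for a proportion $\kappa^{O(1)}B^{-1/2}\log B$.

Take for $B$ a large power of $\kappa$. We get an elliptic $a$, lying in none of the
$\fm_W$, at which the Galois group is preserved. Put $x'=x_a$. Then
$\kappa(s')\leq\kappa^{O(1)}$, and each $w\mu'$ is a Galois conjugate of $\mu'$. The
cocharacters $\mu'-w\mu'$ and their conjugates span the rational cocharacters of $T_a$,
since $\mu'$ acts nontrivially on each $\QQ$-simple factor of $H_V$. Hence
$T'\supset T_a$.

Let $X_{V'}^+$ be any special subdomain through $x'$ with $\kappa(V')\leq\kappa$. Then
$X_V^+\cap X_{V'}^+$ is a special subdomain $X_W^+$. B\'ezout's theorem on the product of
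the normalisations of $V$ and $V'$ gives $\kappa(W)\leq\kappa^{c_1}$. As
$a\in\Lie T'\subset\fm_W$, we must have $X_W^+=X_V^+$. Applied to $V'=\{s'\}$, this shows
that $\kappa(s')>\kappa$. It also applies to the envelope of $s'$, because $s'$-small
numbers are less than $\kappa$.
\end{proof}

\section{Abelian points and Hecke correspondences.}

In this section we prove the theorem on which the article rests. It says that an abelian
point over $s$ makes the cover Hecke-stable over the envelope of $s$.

Let $P\in F(S)[y]$ be monic and separable, of degree $m$. Let $S^0\subset S$ be an affine
open subset, defined by the non-vanishing of a section of a power of $\cL$ over $F$. We
choose it so that the coefficients of $P$ are regular on it and the discriminant of $P$
is invertible.

Let $s$ be a sequence of special points of $S^0$. Let $\nu$ be a combination, with
bounded integer coefficients, of the conjugates of $\mu$. We say that $s$ is
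\emph{$\nu$-abelian} if there are a number field $E^*\supset E$ of bounded degree, and an
extension $\Omega$ of $(E^*)^{\ab}$ of bounded degree, such that $P$ has a root in
$\Omega$ at each of the points $\tilde s\,r_\nu(a)$.

For a special subvariety $V$ meeting $S^0$, let $\cM_V$ be the function field of
$\tilde V$ over $\Qb$. Let $H_\lambda$ be an isotropic simple factor of
$H_{V,\QQ_\ell}$. By strong approximation $H_\lambda^+$ preserves $\tilde V$. It
therefore acts, with open stabilisers, on the set of finite Galois extensions of $\cM_V$
in a fixed algebraic closure. We call the fixed extensions \emph{$\lambda$-stable}.

A Galois subextension of a $\lambda$-stable extension has a finite orbit, so it is
$\lambda$-stable. We say that $P$ has a \emph{$\lambda$-stable root on $V$} if its
restriction to $\tilde V$ has a root in a $\lambda$-stable extension.

\begin{thm}\label{stable}
Let $s$ be $\nu$-abelian, with $\kappa(s)\to\infty$, and let $V$ be its envelope. Let
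$H'$ be a $\QQ$-simple factor of $H_V$ on which $\nu$ acts nontrivially. There is an
exceptional set of at most $(\log\kappa(s))^3$ primes with the following property. Let
$\ell$ be an $s$-small prime that is not exceptional and splits completely in $E$. Then
$P$ has a $\lambda$-stable root on $V$ for every simple factor $H_\lambda$ of
$H'_{\QQ_\ell}$.
\end{thm}

\subsection{A chain of Galois conjugates.}

Write $\kappa=\kappa(s)$. We first declare exceptional the primes $\ell\leq\max(m,n)$ and
those with $K_\ell\neq G(\QQ_\ell)\cap\GL_n(\ZZ_\ell)$. We add the primes that divide
$\disc R_s$ or the discriminant of the trace form on $\fh_V\cap\Mat_n(\ZZ)$. By
Proposition~\ref{height} and Lemma~\ref{basis}, this makes $O(\log\kappa)$ primes.

At any other prime $\ell$ split in $E$, the field $E(s)$ is unramified, by the
reciprocity law. Fix an $\ell$-adic absolute value on $\Qb$. Let $\beta_\ell$ be the Haar
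measure of the set of $g\in\Gal(\Qb/\QQ)$ for which $g(P(s,y))$ fails to have integral
coefficients and unit discriminant. Proposition~\ref{height} gives
$\sum\beta_\ell\log\ell\ll\log\kappa$. We also declare exceptional the
$O((\log\kappa)^2)$ primes with $\beta_\ell>1/\log\kappa$.

Now fix $\ell$ and $H_\lambda$ as in the theorem. The Galois group permutes the
geometric simple factors of $H'$ transitively. So there are places $v,v'$ above $\ell$
such that $\mu_v$ and $\nu_{v'}$ both act nontrivially on $H_\lambda$. In particular
$H_\lambda$ is isotropic.

Extend $v$ to $\Qb$. Choose a Frobenius element $\sigma$ at $v$ with
$\sigma\tilde s=\tilde s\mu_v(\ell)^{\pm1}$; the sign depends only on conventions. We may
assume that $E^*$ is Galois over $\QQ$, of degree $d$. Let
$k\leq(\log\log\kappa)^{O(1)}$ be an integer to be chosen later, and put
$$
u=\mu_v(\ell)^{\pm d},\qquad t=\nu_{v'}(\ell)^{d+1},\qquad
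\Xi=\{t^i,\ t^iu\mid 1\leq i\leq k\}.
$$
For $b\in\Xi$ let $P_b\in\cM_V[y]$ be the polynomial $z\mapsto P(zb,y)$. Each
$\tilde sb$ is conjugate to $\tilde s$ over $E$. So the coefficients and roots of
$P_b(\tilde s,y)$ have height $O(\log\kappa)$.

Choose a root $y_i\in\Omega$ of $P_{t^i}(\tilde s,y)$. For $g\in\Gal(\Qb/E^*)$ the
elements $g^{-1}\sigma^dg$ all agree on $(E^*)^{\ab}$. Hence they have only boundedly
many restrictions to $\Omega$. Since $k\beta_\ell\to0$, we find a set $\cG$ of such $g$,
of measure $\gg1$, with the following two properties.
\begin{itemize}
\item The root $y_i'=g^{-1}\sigma^dg\,y_i$ of $P_{t^iu}(\tilde s,y)$ does not depend on
$g\in\cG$.
\item For $g\in\cG$ and $b\in\Xi$, the polynomial $g(P_b(\tilde s,y))$ has $v$-integral
coefficients and unit discriminant.
\end{itemize}
The roots of these polynomials are then unramified at $v$. So at $v$ we have
\begin{equation}\label{frob}
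gy_i'\equiv(gy_i)^{\ell^d}\pmod\ell\qquad(g\in\cG,\ 1\leq i\leq k).
\end{equation}
Let $\eta_i$ and $\eta_i'$ be the roots of $P_{t^i}$ and $P_{t^iu}$, in the henselian
local ring of $\tilde V$ at $\tilde s$, whose values are $y_i$ and $y_i'$.

\subsection{Independence of Hecke translates.}

\begin{prop}\label{indep}
Suppose that $P$ has no $\lambda$-stable root on $V$. Then the $2^k$ squarefree monomials
in $\eta_1',\dots,\eta_k'$ are linearly independent over
$\cM_V(\eta_1,\dots,\eta_k)$.
\end{prop}

\begin{proof}
The nonzero weight spaces of $\mu_v$ generate $\Lie H_\lambda$. So some eigenvector
$\xi\in\Lie H_\lambda$ of $T$ has nonzero weight for both $\mu_v$ and $\nu_{v'}$. Take it
primitive in $\Mat_n(\ZZ_\ell)$. The lattice $\fh_{V,\QQ_\ell}\cap\Mat_n(\ZZ_\ell)$ is
self-dual and is the sum of its weight spaces. It therefore contains $\xi'$ of the
opposite weight such that $\tr(\xi\xi')$ is a unit. Both $\xi$ and $\xi'$ are nilpotent.

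Write $\Ad(b)\xi=\ell^{j(b)}\xi$. By the choice of the exponents in $t$ and $u$, the
integers $j(b)$, for $b\in\Xi$, are distinct. For $B\subset\Xi$ let $L_B$ be the
splitting field over $\cM_V$ of the $P_b$ with $b\in B$. Its degree is prime to $\ell$.

\medskip\noindent
\emph{Claim.} Suppose that $j_1=\max j(B_1)$ is less than $j_2=\min j(B_2)$. Let $I$ be a
$\lambda$-stable extension of degree prime to $\ell$. Then $(L_{B_1}I)\cap L_{B_2}$ is
$\lambda$-stable.

\medskip
Put $w_1=\exp(\ell^{j_1}\xi)$ and $w_2=\exp(\ell^{-j_2}\xi')$. For $b\in B_1$ we have
$b^{-1}w_1b\in K_\ell$, so $w_1$ fixes $P_b$. Extend $w_1$ to an automorphism of
$L_{B_1}I$. Its $m!$-th power fixes all the roots of these $P_b$. On $\Gal(I/\cM_V)$ it
acts by an inner automorphism, because the map from $H_\lambda^+$ to the outer
automorphism group has an open kernel of finite index.

So a power of the extended automorphism, with exponent prime to $\ell$, commutes with
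$\Gal(L_{B_1}I/\cM_V)$. This power preserves every Galois subextension. So does $w_1$,
since stabilisers are open and $w_1$ generates a pro-$\ell$ group. In the same way $w_2$
preserves every Galois subextension of $L_{B_2}$.

The stabiliser of the intersection thus contains $w_1$ and $w_2$. If the group that they
generate acted boundedly on $\Lie H_\lambda$, their components in $H_\lambda$ would
preserve a lattice in $\QQ_\ell^n$. So would the logarithms of these components, and
$\ell^{j_1-j_2}\tr(\xi\xi')$ would be integral. It is not, and Lemma~\ref{tits} proves
the claim. The claim is trivial if $B_1$ or $B_2$ is empty.

\medskip
Now fix $b=t^iu$. Let $B_-$ and $B_+$ be the subsets of $\Xi$ on which $j$ is
respectively smaller and larger than $j(b)$. Suppose that $\eta_i'\in L_{B_-}L_{B_+}$.
The field $I=L_{B_-\cup\{b\}}\cap L_{B_+}$ is $\lambda$-stable, by the claim. By the
modular law for Galois extensions, $\eta_i'$ lies in $L_{B_-}I$. Hence it lies in
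$(L_{B_-}I)\cap L_{\{b\}}$, which is again $\lambda$-stable.

As $b$ normalises $H_\lambda^+$, it follows that the restriction of $P$ to $\tilde Vb$
has a root in an extension stable under $H_\lambda^+$. But $\tilde Vb$ is the component
through $\tilde sb$ of the Shimura variety of $M_V$. So it is conjugate to $\tilde V$
over $E$, and $P$ has a $\lambda$-stable root on $V$, contrary to our assumption.

Thus no $\eta_i'$ lies in the field generated by the other $2k-1$ roots. This implies the
proposition.
\end{proof}

\subsection{The auxiliary polynomial.}

\begin{proof}[Proof of Theorem \ref{stable}]
Suppose that $P$ has no $\lambda$-stable root on $V$.

For $D\geq1$ let $A_D$ be the $\ZZ$-module spanned by the monomials in the $\eta_i$ and
the coefficients of the $P_b$, of degree at most $D$ in each of these $O(k)$ functions.
Let $r(D)$ be its rank.

The coefficients of the $P_b$ are functions on the image $V_\Xi$ of $\tilde V$ at the
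level $K\cap\bigcap_b bKb^{-1}$, which has index $\ell^{O(k)}$ in $K$. Reduce the powers
of $\eta_i$ by means of $P_{t^i}$. Each element of $A_D$ is then given, over a common
denominator, by $m^k$ sections of $\cL^{O(kD)}$ on $V_\Xi$. These sections are rational
over the field of definition of $V_\Xi$. The usual bound for a Hilbert function in terms
of the degree gives
$$
r(D)\leq\kappa(V)^{c_0}\,\ell^{c_0k}D^{\dim V},
$$
where $c_0$ is a constant independent of $k$.

Put
$$
\theta=\lceil(\log\kappa)^3\rceil,\qquad \rho=2m\ell^d\theta,\qquad
J=\lceil2c_0\log_2\ell\rceil.
$$
These numbers do not depend on $k$. Since $r(1)\geq1$, there is a power $D=\rho^j$, with
$0\leq j<J$, for which
$$
r(\rho D)/r(D)\leq r(\rho^J)^{1/J}\leq\kappa(V)^{c_0}\,2^{k/2}\rho^{\dim V}.
$$
Put $N=\theta D$, so that $N\leq\rho^J$. The numbers $\kappa(V)$ and $\rho^J$ are
$s$-small. We can therefore choose $k\leq(\log\log\kappa)^{O(1)}$ so large that
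\begin{equation}\label{count}
2^kr(D)>N\,r(\rho D)\log_2\ell .
\end{equation}

For a monic polynomial $Q$ with roots $\alpha_1,\dots,\alpha_m$, and for
$\epsilon\in\{0,1\}$, define
$$
S_\epsilon(Q,z)=\sum_{a=1}^m\alpha_a^{\epsilon}\prod_{c\neq a}(z-\alpha_c)^N .
$$
This is a polynomial over $\ZZ$, of degree at most $(m-1)N$ in $z$ and at most $N$ in the
coefficients of $Q$. Suppose that $Q$ is $v$-integral with unit discriminant, and that
$z\equiv\alpha_1$ modulo $\ell$. Then
\begin{equation}\label{approx}
S_\epsilon(Q,z)\equiv\alpha_1^\epsilon\prod_{c\neq1}(z-\alpha_c)^N\pmod{\ell^N},
\end{equation}
and the product is a unit that does not depend on $\epsilon$.

To a family of elements $\Phi_\epsilon\in A_D$, indexed by $\epsilon\in\{0,1\}^k$, we
attach
$$
\Phi=\sum_\epsilon\Phi_\epsilon\prod_i(\eta_i')^{\epsilon_i},\qquad
\Psi=\sum_\epsilon\Phi_\epsilon\prod_iS_{\epsilon_i}\bigl(P_{t^iu},\eta_i^{\ell^d}\bigr).
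$$
The function $\Psi$ lies in $A_{\rho D}$. Choose $r(D)$ linearly independent monomials in
$A_D$. By (\ref{count}) and the box principle, we can take for the $\Phi_\epsilon$
combinations of them, with coefficients in $\{-1,0,1\}$ not all zero, such that
$\Psi\in\ell^NA_{\rho D}$. By Proposition~\ref{indep} the function $\Phi$ is not zero.

Let $\phi\in\Qb$ be the value of $\Phi$ at $\tilde s$. By (\ref{frob}) and
(\ref{approx}), we have $g\phi\equiv0$ modulo $\ell^N$ at $v$ for all $g\in\cG$. If
$\phi\neq0$, the product formula gives $h(\phi)\gg N=\theta D$. On the other hand, $\Phi$
has at most $2^k(D+1)^{O(k)}$ terms, of degree at most $D$ in each of $O(k)$ variables.
So $h(\phi)\ll kD\log\kappa$. As $k\log\kappa=o(\theta)$, we conclude that $\phi=0$.

Replace the $\eta_i$ and $\eta_i'$ in $\Phi$ by roots of the same polynomials, in all
$m^{2k}$ ways. This gives elements of the henselian local ring. The product of the
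nonzero ones is one of their elementary symmetric functions. It is therefore a polynomial
over $\ZZ$, of $s$-small degree, in the coefficients of the $P_b$.

This product is a nonzero function on $V_\Xi$ that vanishes at the image of $\tilde s$. A
component of its zero locus maps onto a subvariety of codimension one in $V$, passing
through $s$, with $s$-small $\kappa$. This contradicts the definition of the envelope.
\end{proof}

\subsection{Passing to another special point.}

\begin{prop}\label{transfer}
Let $V$ be special, and let $x'\in X_V^+$ be a special point with image $s'\in S^0$. Let
$\nu'$ be an integral combination of conjugates of $\mu'$ that lifts to the simply
connected cover of $H_V$. Let $E$ be a Galois number field, and let $R\geq2$ and $B$ be
real numbers with
$$
B\geq(R\,\kappa(s')\log(3|\disc E|))^c,
$$
where $c$ is large enough in terms of $[E:\QQ]$.

Suppose that the following holds for all primes $\ell\leq B$ split in $EE'$, with at most
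$R$ exceptions, and for all places $v\mid\ell$ of $E'$. The polynomial $P$ has a root on
$V$ in a finite Galois extension that is stable under a product of groups $H_\lambda^+$
containing $\nu'_v(\ell)$.

Put $e=(m[E:\QQ])!$. Then some extension of $E'^{\,\ab}$ of degree at most $m!$ contains
a root of $P$ at each of the points $\tilde s'r_{e\nu'}(a)$.
\end{prop}

\begin{proof}
Put $A=E'^{\,\ab}$. The scheme $\tilde V$, the action of the groups $H_\lambda^+$ on it,
and the points $[x',g]$ are all defined over $A$.

Let $Q$ be an irreducible factor of $P$ over $A(\tilde V)$, and let $L_Q$ be its
splitting field over $A(\tilde V)$. Suppose that one root of $Q$ is $\lambda$-stable. Then
all its roots are, since the Galois and Hecke actions commute. So $L_Q\Qb$ is
$\lambda$-stable. The group $H_\lambda^+$ is generated by the stabiliser of $L_Q$ and
finitely many other elements. Hence it preserves $L_QA'$ for some finite Galois extension
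$A'/A$. Then $L_Q$ has a finite orbit, so $H_\lambda^+$ preserves $L_Q$ itself.

Let $C$ be the quotient of $(\Af\otimes E')^*$ by the subgroup of ideles $a$ for which
$\tilde s'r_{\nu'}(a)$ maps to $s'$. It has order at most $\kappa(s')$. It is a quotient
of the ray class group modulo a bounded multiple of $\disc R_{s'}$. Apply (C) over $EE'$.
We find a subgroup of $C$, of index at most $[E:\QQ]$, each element of which is the class
of a place $v$ as in the hypothesis.

Each such place gives one of the at most $m$ factors $Q$. So for some $Q$, the places $v$
such that $\nu'_v(\ell)$ preserves $L_Q$ generate a subgroup of $C$ of index at most
$m[E:\QQ]$. This subgroup contains all $e$-th powers. Every point $\tilde s'r_{e\nu'}(a)$
therefore has the same image in $S$ as a point $\tilde s'g$, where $g$ preserves both
$\tilde V$ and $L_Q$.

The normalisation of $\tilde V$ in $L_Q$ has the same residue field above $\tilde s'g$ as
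above $\tilde s'$. This field is Galois of degree at most $m!$ over $A$, and it contains
a root of $P(\tilde s'g,y)$.
\end{proof}

\section{Proof of main results.}

We first treat adjoint groups. Put $\cM=\cM_S$; it is a subfield of $\cM^+$. A sequence
of points of $S$ is \emph{generic} if it eventually leaves every proper closed subset.

\begin{prop}\label{adj}
Suppose that $P$ is irreducible over $\cM$. Suppose that some generic sequence of special
points is $e\mu$-abelian, for a fixed $e\geq1$. Then the normalised cover of $X^+$ defined
by $P$ is unramified. If $G$ satisfies $(*)$, then $P$ splits over $\cM^+$.
\end{prop}

\begin{proof}
We use induction on the number of $\QQ$-simple factors of $G$; for the trivial group
there is nothing to prove. We may shrink $K$ and $S^0$ and enlarge $F$ whenever this is
convenient.

\medskip\noindent
\emph{Step 1: reaching the envelope $S$.}
Consider the sequences $s$, with $\kappa(s)\to\infty$ and envelope $V$, that have the
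following two properties. The subvariety $V$ contains the given generic sequence, and $s$
is $\nu$-abelian for some $\nu$ acting nontrivially on a $\QQ$-simple factor $H'$ of
$H_V$. The given sequence is one of them. Choose one for which $\dim V$ is maximal.

Suppose that $\kappa(V)\to\infty$. Let $s'$ be given by Theorem~\ref{env}(2) with
$\kappa=\kappa(V)$. Its envelope $V'$ contains $V$ and satisfies $\kappa(V')<\kappa(V)$.
Hence $\dim V'>\dim V$. As $V'$ meets $S^0$, the point $s'$ lies in $S^0$.

Choose a geometric simple factor of $H'$ on which $\mu'$ acts nontrivially, and an
element $w$ of its Weyl group with $\nu'=\mu'-w\mu'\neq0$. This $\nu'$ is a difference of
conjugates of $\mu'$, and it lies in the coroot lattice of the chosen factor. So for
$\ell$ split in $E'$, each $\nu'_v(\ell)$ lies in $H_\lambda^+$ for some simple factor
$H_\lambda$ of $H'_{\QQ_\ell}$.

The number $\kappa(s')$ is $s$-small. By Theorem~\ref{stable} we may therefore apply
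Proposition~\ref{transfer}, with $R=(\log\kappa(s))^3$ and an $s$-small $B$. It shows that
$s'$ is $e'\nu'$-abelian for a bounded $e'$. As $\nu'$ is a nonzero cocharacter of
$H_V\subset H_{V'}$, this contradicts the maximality of $\dim V$.

So $\kappa(V)$ is bounded, and $V$ is constant by Proposition~\ref{finite}. As $V$
contains a generic sequence, $V=S$. Write $G=G_1\times G_2$ with $G_1=H'$, and let $L$ be
the splitting field of $P$ over $\cM$. Theorem~\ref{stable} now gives the following.

\medskip\noindent
$(\dagger)$ \emph{The field $L$ is stable under $G_1(\QQ_\ell)^+=\prod H_\lambda^+$ for
all $s$-small primes $\ell$ split in $E$, with at most $(\log\kappa(s))^3$ exceptions.}

\medskip\noindent
\emph{Step 2: splitting off $G_1$.}
We may assume that $S=S_1\times S_2$. Let $\cM_1,\cM_2$ be the fields attached to the
factors. The branch locus of $P$ in $X^+$ is closed and depends only on $L$. By
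$(\dagger)$ for one prime, and strong approximation, it is preserved by a dense subgroup
of $G_1(\RR)^+$. So the cover is \'etale over $S_1\times S_2'$, for a dense open subset
$S_2'$ of $S_2$.

The fundamental group of this product is the product of the fundamental groups. Hence
$L\subset L_1L_2$, where $L_i/\cM_i$ is the Galois extension obtained by restricting $L$
to a general slice parallel to $S_i$. The extension $L_1$ is unramified over $X_1^+$, and
it satisfies $(\dagger)$.

Let $y_1$ generate $L_1$ over $\cM_1$, with minimal polynomial $P_1$. We may assume that
the roots of $P_1$ are polynomials in one another over $F(S_1)$. Apply
Proposition~\ref{transfer} to $P_1$, to $V=S_1$, and to any one special point $s'$ of
$S_1^0$. For $\nu'$ take a fixed multiple of $\mu'$ that lifts to the simply connected
cover. The hypothesis is supplied by $(\dagger)$, at a large enough index. The resulting
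bounds do not depend on $s'$. So there is $e_1\geq1$ such that \emph{every} sequence of
special points of $S_1^0$ is $e_1\mu$-abelian for $P_1$.

Let $y\in L$ be a root of $P$. Since $\Gal(L_1L_2/L_1\cM_2)=\Gal(L_2/\cM_2)$, there is
$y_2\in L_2$ with
$$
\cM(y_1,y)=\cM(y_1,y_2).
$$
Let $P_2$ be the minimal polynomial of $y_2$ over $\cM_2$. After raising the level, $y_2$
is a polynomial in $y$ and $y_1$ with coefficients in $F(S)$. So at a point of a suitable
dense open subset, any field that contains the coordinates of the point, a root of $P$ and
a root of $P_1$ also contains a root of $P_2$.

Now take the given generic sequence, and form the compositum of the fields $\Omega$ for
$P$ and for $P_1$. It follows that the projection of the sequence to $S_2$ is
$e_2\mu$-abelian for $P_2$, for some $e_2\geq1$. By induction $y_2$ is unramified over
$X_2^+$. Hence $y$ is unramified over $X^+$, which is the first assertion.

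\medskip\noindent
\emph{Step 3: the congruence property.}
Assume $(*)$. By induction $y_2\in\cM_2^+$, so it suffices to prove that
$L_1\subset\cM_1^+$. Let $\Pi$ be the set of primes $\ell$ such that $G_1$ splits over
$\QQ_\ell$ and $G_1(\QQ_\ell)^+$ preserves $L_1$.

Let $B\to\infty$ be any sequence. Apply Theorem~\ref{env}(2) to $V=S_1$, with
$\log\kappa=B^\delta$ for a small constant $\delta>0$. The resulting $s'$ has envelope
$S_1$, and it is $e_1\mu'$-abelian for $P_1$ by Step~2. The field $E'$ splits $G_1$. By
Theorem~\ref{stable} and (C), the set $\Pi$ contains $\gg B/\log B$ primes up to $B$.

Hence, for a large constant $a$, the sum of $1/\ell$ over $\Pi\cap(a^j,a^{j+1}]$ is
$\gg1/j$ for large $j$. Thinning out each of these intervals, we replace $\Pi$ by a subset
that has a positive Dirichlet density.

Write the simply connected cover of $G_1$ as the restriction of scalars of an absolutely
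almost simple group $\bf G$ over a totally real field $F_1$. We use three results.
\begin{itemize}
\item The Margulis-Platonov conjecture holds for $\bf G$ \cite{O2}.
\item Consider a set of places that contains the archimedean ones and no finite
anisotropic one. Suppose that its places split in the field over which $\bf G$ becomes an
inner form have positive Dirichlet density. Given the Margulis-Platonov conjecture, the
congruence kernel of $\bf G$ for this set is trivial \cite{Ra}. This applies to the places
above $\Pi\cup\{\infty\}$.
\item Given the Margulis-Platonov conjecture, the largest central quotient of the
congruence kernel for the archimedean places is dual to the metaplectic kernel. Under
$(*)$ the latter is trivial if $\bf G$ is not topologically simply connected at some real
place \cite{PR1,PR2}. This applies at a non-compact place, which is of hermitian type.
\end{itemize}

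Let $\hat G$ be the completion of ${\bf G}(F_1)$ with respect to its arithmetic
subgroups, and let $C$ be the kernel of $\hat G\to{\bf G}(\Af\otimes F_1)$. As $L_1$ is
unramified, $L_1\cM_1^+$ corresponds to an open normal subgroup $N$ of $C$. Let $G_\Pi$ be
the restricted product of the local groups above $\Pi$. It has no proper open subgroup of
finite index, and its preimage in $\hat G$ normalises $N$.

Divide $\hat G$ by the intersection of the conjugates of $N$, and let $\bar C$ be the
image of $C$. Let $U$ be the intersection of the open subgroups of finite index in the
preimage of $G_\Pi$. Then $U$ is normal and centralises $\bar C$. As $\bar C$ is
profinite, $U$ maps onto $G_\Pi$ and has no proper open subgroup of finite index.

Dividing further by $U$ exhibits $\bar C/(\bar C\cap U)$ as a quotient of the congruence
kernel for $\Pi\cup\{\infty\}$. So $\bar C\subset U$. Let $g$ lie over the factor
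complementary to $G_\Pi$. Then $u\mapsto[g,u]$ is a continuous homomorphism from $U$ to
$\bar C$, hence trivial. Thus $\bar C$ is central, and therefore trivial. This means that
$L_1\subset\cM_1^+$.
\end{proof}

\begin{lem}\label{start}
Let $s$ be a sequence of special points of $S^0$. Suppose that $P(s,y)$ has a root $y_0$
in an abelian extension of $E^*\Qcm$, where $E^*$ has bounded degree. Then $s$ is
$e\mu$-abelian for some fixed $e\geq1$.
\end{lem}

\begin{proof}
We may assume that $E^*$ contains $E$ and is Galois over $\QQ$, of degree $d$. Put
$$
\Omega=(E^*)^{\ab}(y_0),\qquad {\mathcal K}=(E^*\Qcm)^{\ab},\qquad
{\mathcal N}=\Gal({\mathcal K}/E^*\Qcm).
$$
The group $\mathcal N$ is abelian, and it is normal in $\Gal({\mathcal K}/E^*)$.

Let $g\in\Gal({\mathcal K}/\Omega)$. The map $\tau\mapsto\tau^{-1}g\tau g^{-1}$ is an
endomorphism of $\mathcal N$. Its image fixes $(E^*)^{\ab}$, so it permutes the roots of
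$P(s,y)$ that lie in $\mathcal K$. If $\tau$ is an $m!$-th power, it follows that
$g\tau y_0=\tau y_0$. Hence $\tau y_0\in\Omega$ for all such $\tau$.

The splitting field $E_0$ of $T$ is a CM field, and $\bar\mu=-\mu$. For an idele $a$ of
$E_0$, the Artin symbol of $a/\bar a$ is trivial on $E_0^{\ab}\cap\Qcm$, because complex
conjugation is central there. So it is the restriction of an element of $\Gal(\Qb/\Qcm)$,
whose $d$-th power gives an element of $\mathcal N$. By the reciprocity law, the $m!$-th
powers of these elements carry $\tilde s$ to all the points $\tilde s\,r_{e\mu}(a)$, with
$e=2d\cdot m!$.
\end{proof}

\subsection{Arbitrary Shimura varieties.}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem~\ref{AO}, the closure $Z$ of $f(Y)$ is the image of some $X_M^+\times\{g\}$,
where $M$ is the generic Mumford-Tate group. The normalisation of $Z$ is
$\Gamma_Z\bs X_M^+$. Here $\Gamma_Z$ is the group of automorphisms induced by the
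stabiliser of $X_M^+$ in $G(\QQ)\cap gKg^{-1}$.

A component $S_M$ of a Shimura variety for $M$ has finite surjective maps both to $Z$ and
to a component $S$ of a Shimura variety for $M^{\rm ad}$, of neat level. The points of
$Y\times_ZS_M$ lying over the given set form an abelian set, because the special points of
$S_M$ do. They are Zariski dense in a component $Y'$ that dominates $Y$.

Let $y$ generate $\Qb(Y')$ over $\Qb(S)$, and let $P$ be its minimal polynomial over
$\cM$. After raising the level and enlarging $F$, we have $P\in F(S)[y]$. The values of
$y$ give a generic sequence of special points that satisfies the hypothesis of
Lemma~\ref{start}. So Proposition~\ref{adj} applies.

As $X_M^+$ is simply connected, $y$ is a meromorphic function on $X_M^+$. It is invariant
under a normal subgroup $\Gamma_1$ of finite index in $\Gamma_Z$. Thus $\CC(Y)$ lies
between the function fields of $\Gamma_Z\bs X_M^+$ and $\Gamma_1\bs X_M^+$. By Galois
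theory it is the function field of $\Gamma'\bs X_M^+$, for an intermediate group
$\Gamma'$. If $M^{\rm ad}$ satisfies $(*)$, then $y\in\cM^+$, so $\Gamma'$ contains the
image of a congruence subgroup. If $Y$ is a curve, then $M^{\rm ad}$ is of type $A_1$ and
satisfies $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Over a dense open subset of $S$, the nontrivial factorisations of $P$ into two monic
polynomials are parametrised by a finite \'etale cover. As $P$ is irreducible over
$\cM^+$, no component of this cover is of Hodge type. By Theorem~\ref{main}, its
$(F\Qcm)^{\ab}$-rational points over special points are not Zariski dense in any
component. So the special points at which $P(s,y)$ is undefined or reducible are not
Zariski dense in $S$. By Theorem~\ref{AO} their closure is a finite union of proper
subvarieties of Hodge type.
\end{proof}

\end{document}
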